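\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbb A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
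\newcommand{\cB}{\mathcal B}
\newcommand{\sA}{s_{\mathrm A}}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\dLY}{\dim_{\mathrm{LY}}}

\begin{document}
\title{\textbf{On the dimension of limit sets of arbitrary Anosov representations: the formula and its applications}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the dimension of the limit set of every projective Anosov representation in $\SL_d(\R)$. No irreducibility, semisimplicity or Zariski density is assumed. The Hausdorff and box dimensions both equal the affinity exponent of the action on the Zariski closure of the limit set.

There are two main applications, which answer three questions of Li, Pan and Xu.
\begin{enumerate}
\item We determine when the dimension is smaller than the usual affinity exponent. In particular, we establish the dimension jump for reducible representations in the Barbot component.
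\item For Borel Anosov representations, and so for all Anosov representations in $\SL_3(\R)$, we show that a Patterson--Sullivan measure has the dimension of the limit set.
\end{enumerate}

These results come from a dichotomy for the Oseledets projections of Gibbs measures on the limit set: either the conditional measures on the fibres are atomic, or the projected measure has the dimension of the projected variety.
\end{abstract}

\tableofcontents

\section{Introduction}

Let a hyperbolic group act on $\PP(\R^d)$ through an Anosov representation. We consider two problems.
\begin{enumerate}
\item (\textbf{dimension of the limit set}) Find a formula that is valid whatever the Zariski closure of the group may be.
\item (\textbf{dimension of measures}) Find dynamically defined measures on the limit set that attain this dimension.
\end{enumerate}

\subsection{Hausdorff dimension of limit sets}

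Throughout, $\Gamma$ is a non-elementary hyperbolic group with a word length $|\cdot|$, and $V=\R^d$. We write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values.

\begin{defi}
A representation $\rho:\Gamma\to\SL(V)$ is \emph{projective Anosov} if $(\sigma_1/\sigma_2)(\rho(\gamma))\ge C^{-1}e^{c|\gamma|}$ for some $C,c>0$ and all $\gamma$. It is \emph{Borel Anosov} if the same holds for every ratio $\sigma_i/\sigma_{i+1}$. Its \emph{limit set} $L(\rho)\subset\PP(V)$ is the image of the boundary map $\xi:\partial\Gamma\to\PP(V)$.
\end{defi}

By Sullivan's theorem \cite{Sul}, the dimension of the limit set of a convex cocompact Kleinian group is a critical exponent. For Anosov representations, Pozzetti, Sambarino and Wienhard \cite{PSW} bounded $\dH L(\rho)$ above by the \emph{affinity exponent} $\sA(\rho)$. Li, Pan and Xu \cite{LPX}, using \cite{JLPX}, proved equality for irreducible representations in $\SL_3(\R)$. They observed that equality can fail for reducible ones and asked for a classification of the failures in $\SL_d(\R)$, pointing out that this is delicate already for $d=4$.

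The affine theory suggests that the answer could be complicated. There, reducible linear parts give rise to the Bedford--McMullen carpets, whose Hausdorff and box dimensions differ. We show that nothing of this kind happens for Anosov groups. The only obstruction to equality is that the limit set may lie in a proper subvariety, and the formula is restored by differentiating along that subvariety.

\medskip\noindent\textbf{The affinity exponent of the Zariski closure.}
Let $X$ be the Zariski closure of $L(\rho)$ in $\PP(V)$ and let $D=\dim X$. The variety $X$ is smooth along $L(\rho)$ (Lemma \ref{lem:orbit}). For a linear map $A$ and $k=\lfloor s\rfloor$, put $\varphi^s(A)=\sigma_1\cdots\sigma_k\sigma_{k+1}^{s-k}(A)$. For $\gamma\in\Gamma$, let $L_\gamma$ be the set of points $\xi(\zeta)$ such that $\gamma$ lies on a geodesic ray from the identity to $\gamma\zeta$. Define
\begin{equation}\label{eq:series}
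\Phi^s(\gamma)=\sup_{x\in L_\gamma}\varphi^s\big(D_x\rho(\gamma)|_{T_xX}\big),\qquad
s_X(\rho)=\inf\Big\{s\in[0,D]:\sum_{\gamma\in\Gamma}\Phi^s(\gamma)<\infty\Big\},
\end{equation}
with $\sup\emptyset=0$ and $\inf\emptyset=D$. Replacing $X$ by $\PP(V)$ in this definition gives $\sA(\rho)$. Hence $s_X(\rho)\le\sA(\rho)$.

\begin{thm}\label{thm:main}
Let $d\ge2$ and let $\rho:\Gamma\to\SL_d(\R)$ be any projective Anosov representation. Then
\[\dH L(\rho)=\dim_{\mathrm B}L(\rho)=s_X(\rho).\]
In particular, $\dH L(\rho)=\sA(\rho)$ whenever $L(\rho)$ is Zariski dense in $\PP(\R^d)$.
\end{thm}

A $P$-Anosov representation in a linear semisimple group $G$ becomes projective Anosov under a suitable equivariant embedding of $G/P$ in a projective space \cite{GW}. So the theorem computes the dimension of every Anosov limit set in every flag manifold. The Zariski closure of the group may have several simple factors, compact factors, a central torus and a unipotent radical.

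\subsubsection{Classification and dimension jump}

For Borel Anosov representations the answer is explicit. Let $\xi^1(\zeta)\subset\dots\subset\xi^d(\zeta)=V$ be the limit flag, and let $\widehat T_\zeta\subset V$ be the subspace whose projectivization is tangent to $X$ at $\xi(\zeta)$. The set
\[I=\{i\ge2:\widehat T_\zeta\cap\xi^i(\zeta)\ne\widehat T_\zeta\cap\xi^{i-1}(\zeta)\}=\{i_1<\dots<i_D\}\]
does not depend on $\zeta$. Let $\kappa=(\log\sigma_i)_i$ be the Cartan projection. For $k=\lfloor s\rfloor$, put
\[\psi^I_s(\lambda)=\sum_{l\le k}(\lambda_1-\lambda_{i_l})+(s-k)(\lambda_1-\lambda_{i_{k+1}}).\]

\begin{thm}\label{thm:borel}
Let $\rho$ be Borel Anosov. Then $\dH L(\rho)$ is the critical value of $s\in[0,D]$ for the series $\sum_\gamma\exp(-\psi^I_s(\kappa(\rho(\gamma))))$. It equals $\sA(\rho)$ if and only if $I$ contains $2,3,\dots,\lceil\sA(\rho)\rceil+1$.
\end{thm}

Now let $\Gamma$ be a closed surface group, let $\rho_0:\Gamma\to\SL_2(\R)$ be Fuchsian, and put $\rho_1=\rho_0\oplus1$. By \cite{LPX}, irreducible representations near $\rho_1$ have limit sets of dimension close to $3/2$. The non-semisimple reducible case was left open there.

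\begin{cor}\label{cor:jump}
For every $\epsilon>0$ there is a neighbourhood of $\rho_1$ in $\Hom(\Gamma,\SL_3(\R))$ in which every $\rho$ that preserves no projective line satisfies $|\dH L(\rho)-3/2|\le\epsilon$.
\end{cor}

Applied to $\rho$ and to its dual, this confirms both open entries of the table in \cite[\S1.3]{LPX}.

\subsubsection{Patterson--Sullivan measures}

As in \cite{LPX}, the Hausdorff dimension of a probability measure is the least dimension of a set of full measure. The next theorem answers the last question of that paper. It is new even for Zariski dense subgroups of $\SL_3(\R)$.

\begin{thm}\label{thm:PS}
Let $\rho$ be Borel Anosov and let $s=\dH L(\rho)$. Then the Patterson--Sullivan measure of the linear form $\psi^I_s$, normalized to have critical exponent one, projects to a measure of Hausdorff dimension $s$ on $L(\rho)$.
\end{thm}

\subsection{Dimension of Gibbs measures}

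Passing to a subgroup of finite index, we assume that the Zariski closure $H$ of $\rho(\Gamma)$ is Zariski connected. We often write $\gamma$ for $\rho(\gamma)$.

Consider a finite strongly connected directed graph whose edges are labelled by elements of $\Gamma$. For a finite path $w$, let $g_w$ be the product of its labels. Let $\Omega$ be the space of bi-infinite paths, with the shift $\sigma$. We call $a=\omega_{[0,\infty)}$ the \emph{address} of $\omega\in\Omega$, and $b=\omega_{(-\infty,0)}$ its \emph{history}.

\begin{defi}\label{def:gibbs}
A \emph{Gibbs system} is such a graph with an ergodic $\sigma$-invariant probability measure $\bP$ on $\Omega$, such that:
\begin{itemize}
\item[(G1)] $|g_w|\ge c|w|-C$ for all finite paths $w$;
\item[(G2)] the map $a\mapsto\zeta^+=\lim_ng_{\omega[0,n)}\in\partial\Gamma$ is finite-to-one;
\item[(G3)] the loops at a vertex give a Zariski dense subsemigroup of $H$;
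\item[(G4)] cylinders have positive measure, and $C^{-1}\le\bP[ww']/(\bP[w]\bP[w'])\le C$ whenever $ww'$ is a path.
\end{itemize}
We put $x(\omega)=\xi(\zeta^+)$ and let $\mu$ be the law of $x$.
\end{defi}

If there is one vertex and $\bP$ is a Bernoulli measure, then $\mu$ is a stationary measure.

Let $h$ be the entropy of $\bP$. Let $0<\chi_1<\dots<\chi_J$ be the Lyapunov rates of contraction on $TX$, with multiplicities $d_j$. Put $D_j=\sum_{l\le j}d_l$ and $S_j=\sum_{l\le j}d_l\chi_l$. Let $\psi^s$ be the piecewise linear function of $s\in[0,D]$ that vanishes at $0$ and takes the value $S_j$ at $D_j$. The \emph{Lyapunov dimension} is
\begin{equation}\label{eq:LY}
\dLY\bP=\max\{s\in[0,D]:\psi^s\le h\}=\sum_{j=1}^J\Big(\frac1{\chi_j}-\frac1{\chi_{j+1}}\Big)\min(h,S_j),
\end{equation}
where $1/\chi_{J+1}=0$.

\begin{thm}\label{thm:measure}
For a Gibbs system, every Borel set of positive $\mu$-measure has Hausdorff dimension at least $\dLY\bP$.
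\end{thm}

This is deduced from a projection theorem. Let $\lambda_1$ be the top Lyapunov exponent on $V$. The sum $W_j(b)\subset V$ of the Oseledets spaces with exponents less than $\lambda_1-\chi_j$ depends only on the history. Let $\pi_{j,b}$ be the linear projection from $\PP(V)$ to $\PP(V/W_j(b))$. The image of $X$ has dimension $D_j$.

\begin{thm}\label{thm:projection}
For a Gibbs system and $1\le j\le J$, one of the following holds.
\begin{enumerate}
\item[(1)] Almost surely, the conditional law of the address given $b$ and $\pi_{j,b}x$ is purely atomic.
\item[(2)] For every $\epsilon>0$ and all small $r$, there is a set $G$ with $\bP(G)\ge1-\epsilon$ such that
\[\bP\big(G\cap\{\pi_{j,b}x\in B\}\mid b\big)\le r^{D_j-\epsilon}\]
for almost every $b$ and every ball $B$ of radius $r$.
\end{enumerate}
\end{thm}

\subsection{Earlier work and the idea of the proof}

The proof in \cite{LPX} builds on B\'ar\'any, Hochman and Rapaport \cite{BHR} and on Hochman's inverse theorem for entropy. For the upper bound in flag manifolds, see Ledrappier and Lessa \cite{LL}. For special classes of groups in higher dimension, see \cite{Duf,Yao,Sta}. The reducible case of Corollary \ref{cor:jump} is an analogue for surface groups of the theorem of Ren and Shen on Weierstrass graphs \cite{RS}.

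The closest recent work is that of Li, Pan and Zhang \cite{LPZ}. They prove the dimension formula for self-affine sets in $\R^d$ with Zariski dense linear parts and the strong open set condition. Their projection theorem needs a simple Lyapunov spectrum and a non-concentration condition. Following Wu \cite{Wu} and \cite{LPTX}, they use the conditional measures on the fibres of a projection, together with a nearby projection, as the source of dimension. We use the same source. In our setting, however, the spectrum may have multiplicities, the variety is curved, and different directions come into play at unrelated scales.

We therefore replace entropy growth by a drift argument in the spirit of Benoist and Quint \cite{BQ}. Here is the planar picture. In a thin tube around a typical fibre, the measure is almost a product of a transverse measure and the fibre measure. The same is true for a second projection, whose angle with the first is the width of the tube. The two product structures differ by a shear. So the transverse measure is almost invariant under the translations by which the shear moves one point of the fibre relative to another. If the fibre measure has no atoms, the transverse measure is therefore almost uniform.

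In general the tube must be fitted to the displacements, and its blow-up is a nilpotent Lie group. Two more ingredients make this work. The first is that the Zariski closures of the fibre measures are cosets of one fixed group. This uses Ledrappier's invariance principle \cite{Led} and an argument modelled on the study of leafwise measures in \cite{EL}. The second is that the transversality of the Anosov boundary maps forces the displacements to reach every direction of $X$. This is what excludes carpets.

\subsection{Further questions}

\begin{ques}
Does Theorem \ref{thm:PS} have an analogue for representations that are not Borel Anosov?
\end{ques}

\begin{ques}
In case (2) of Theorem \ref{thm:projection}, are the projected measures absolutely continuous?
\end{ques}

\noindent\textbf{Organization of the paper.}
Section \ref{sec:prelim} contains the preparations and the upper bound. Theorem \ref{thm:projection} is proved in Sections \ref{sec:fibres} and \ref{sec:drift}, and Theorem \ref{thm:measure} in Section \ref{sec:measure}. The results on limit sets are proved in Section \ref{sec:proofs}.

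\subsection*{Notation}
Gothic letters denote Lie algebras. We identify a simply connected nilpotent group with its Lie algebra by $\exp$, so its connected subgroups are linear subspaces. A measure on an irreducible real variety is \emph{diffuse} if every proper subvariety has measure zero. A Dirac mass is diffuse on a point, and a product of diffuse measures is diffuse. The constants $c,C>0$ may change from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{The limit set and its Zariski closure}

We use the following standard facts \cite{BPS,GGKW}.
\begin{itemize}
\item[(A1)] Besides $\xi$, there is a continuous equivariant map $\xi^*$ from $\partial\Gamma$ to the hyperplanes of $V$. One has $\xi(\zeta)\subset\xi^*(\zeta')$ if and only if $\zeta=\zeta'$.
\item[(A2)] For $x\in L_\gamma$, the singular values of $D_x\gamma$ on $T_x\PP(V)$ are uniformly comparable to $(\sigma_i/\sigma_1)(\gamma)$, $2\le i\le d$.
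\item[(A3)] Along a quasi-geodesic from $\zeta^-$ to $\zeta^+$, the splitting $\xi(\zeta^+)\oplus(\xi^*(\zeta^+)\cap\xi^*(\zeta^-))\oplus\xi(\zeta^-)$ is dominated.
\end{itemize}

If $x\in L_\gamma$, then every quasi-geodesic ray with endpoint $\xi^{-1}(\gamma x)$ and given constants passes within a bounded distance of $\gamma$. Multiplying $\gamma$ by a bounded element changes $\varphi^s$ by a bounded factor. Hence the convergence of the series in \eqref{eq:series} is not affected by changing the generators, by passing to a subgroup of finite index, or by using only shortlex rays. From now on, $H$ is Zariski connected.

\begin{lem}\label{lem:orbit}
The variety $X$ is irreducible. The set $L(\rho)$ lies in a single $H$-orbit, which is open in the smooth locus of $X$.
\end{lem}
\begin{proof}
The action on $L(\rho)$ is minimal, so $Hx$ is Zariski dense in $X$ for each $x\in L(\rho)$. Thus $X$ is irreducible and each such orbit is open in its smooth locus. These orbits cut $L(\rho)$ into disjoint open invariant sets, and by minimality there is only one.
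\end{proof}

The infinite shortlex words form a subshift $\Sigma$. On it, the functions $\log\varphi^s(D_{x(\sigma^na)}g_{a[0,n)}|_{TX})$ form a subadditive sequence. Its pressure $P(s)$ is continuous, and it is strictly decreasing by (A2). The number $s_X(\rho)$ is the zero of $P$, or $D$ if there is no zero. The subadditive variational principle \cite{CFH} gives
\begin{equation}\label{eq:VP}
P(s)=\sup\{h-\psi^s\},
\end{equation}
where the supremum is over ergodic measures on $\Sigma$, and $h$ and $\psi^s$ are defined as in the introduction.

The next bound is obtained by the block covering method of Feng and Simon \cite{FS}.

\begin{prop}\label{prop:upper}
We have $\overline{\dim}_{\mathrm B}L(\rho)\le s_X(\rho)$.
\end{prop}
\begin{proof}
Let $s_X(\rho)<s<D$ and $k=\lfloor s\rfloor$. By (A2), $\sum_{|\gamma|=n}\Phi^s(\gamma)$ decays exponentially in $n$. For $|\gamma|=n$ and $x\in L_\gamma$, say that $(\gamma,x)$ has \emph{type} $(\gamma,i)$ if $2^{-i-1}<\sigma_{k+1}(D_x\gamma|_{T_xX})\le2^{-i}$. For large $n$ we have $1\le i\le Cn$.

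Let $F\subset L_\gamma$ have diameter at most $r\le\delta(n)$, and suppose that all its points have type $(\gamma,i)$. In a chart of $X$, the set $\gamma F$ lies within $2^{-i}r$ of an ellipsoid whose axes are $Cr$ times the singular values. So $\gamma F$ is covered by $C_0\Phi^s(\gamma)2^{is}$ sets of diameter $2^{-i}r$, with $C_0$ independent of $n$. Fix $n$ so that the sum of $C_0\Phi^s(\gamma)$ over all types is at most $1/2$.

Given $r>0$ and $x\in L(\rho)$, cut a geodesic ray to $\xi^{-1}(x)$ into segments $\gamma_1,\gamma_2,\dots$ of length $n$. Record the types $(\gamma_m,i_m)$ of the pairs $(\gamma_m,(\gamma_1\cdots\gamma_m)^{-1}x)$ until $2^{i_1+\dots+i_m}$ first exceeds $1/r$. Apply the previous paragraph to the last segment, then to the one before it, and so on. The points with a given list of types are covered by $Cr^{-s}\prod_lC_0\Phi^s(\gamma_l)$ sets of diameter $r$. The sum over all lists is at most $Cr^{-s}$.
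\end{proof}

\subsection{Oseledets frames}\label{sec:frames}

In this subsection, $(\Omega,\bP)$ is any two-sided ergodic process with labels in a finite subset of $\Gamma$ whose paths are quasi-geodesics. Let $V=\bigoplus_{i=1}^pV_i(\omega)$ be the Oseledets splitting, with exponents $\lambda_1>\dots>\lambda_p$. Thus $V_i(\omega)=g_{\omega_0}V_i(\sigma\omega)$, and on $V_i(\omega)$ the maps $g_{\omega[-n,0)}$ and $g_{\omega[0,n)}^{-1}$ grow at the rates $\lambda_i$ and $-\lambda_i$. Put $\zeta^-=\lim_n g_{\omega[-n,0)}^{-1}$. By (A3),
\begin{equation}\label{eq:ends}
V_1(\omega)=\xi(\zeta^+),\quad V_p(\omega)=\xi(\zeta^-),\quad\bigoplus_{i<p}V_i(\omega)=\xi^*(\zeta^+),\quad\bigoplus_{i>1}V_i(\omega)=\xi^*(\zeta^-).
\end{equation}

\begin{lem}\label{lem:frame}
There is $\Lambda\in\fh$, with eigenspaces $V_i$ and eigenvalues $\lambda_i$, such that for almost every $\omega$ some $f\in H$ satisfies $fV_i=V_i(\omega)$ for all $i$.
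\end{lem}
\begin{proof}
Let $\Lambda(\omega)$ act on $V_i(\omega)$ by $\lambda_i$. By Chevalley's theorem, $H$ is the stabilizer of a line in a tensor representation of $\GL(V)$. The Oseledets spaces of this representation are the eigenspaces of $\Lambda(\omega)$, and an invariant line lies in one of them. Hence $\Lambda(\omega)\in\fh$. We have $\Lambda(\omega)=\Ad(g_{\omega_0})\Lambda(\sigma\omega)$, and $H$-orbits are locally closed. By ergodicity, $\Lambda(\omega)$ lies almost surely in one orbit.
\end{proof}

We call such an $f$ a \emph{frame} of $\omega$. Let $\fh=\bigoplus_\chi\fh_\chi$ be the eigenspace decomposition of $\operatorname{ad}\Lambda$. Let $M$ be the centralizer of $\Lambda$ in $H$. Let $N$ and $N^+$ be the unipotent groups with Lie algebras $\fh_{<0}$ and $\fh_{>0}$, and put $P^+=MN^+$ and $P^-=MN$.

For any connected linear algebraic group, multiplication identifies $N\times M\times N^+$ with a Zariski open subset of $H$ \cite[\S2.1]{CGP}. The groups $P^+$ and $P^-$ are the stabilizers of the flags $(\bigoplus_{l\le i}V_l)_i$ and $(\bigoplus_{l\ge i}V_l)_i$. The frames of $\omega$ form a coset $fM$, and
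\[\alpha=fP^+\in\cF:=H/P^+,\qquad\beta=fP^-\in\cF^-:=H/P^-\]
depend only on the address and only on the history, respectively.

Choose a measurable lift $f^-(b)\in H$ of $\beta(b)$. There is a unique frame of the form
\[f(\omega)=f^-(b)u(\omega),\qquad u(\omega)\in N.\]
Put $\ell_n(\omega)=f(\omega)^{-1}g_{\omega[0,n)}f(\sigma^n\omega)\in M$. The element
\begin{equation}\label{eq:p}
p_n=f^-(b)^{-1}g_{\omega[0,n)}f^-(b(\sigma^n\omega))=u(\omega)\,\ell_n(\omega)\,u(\sigma^n\omega)^{-1}\in P^-
\end{equation}
depends only on $b$ and $\omega_{[0,n)}$. The same is therefore true of its $M$-component $\ell_n$.

The frame identifies $\fh_\chi$ with the subquotient $\Ad(f)\fh_{\le\chi}/\Ad(f)\fh_{<\chi}$ of $\fh$. This identification depends only on $b$, because $N$ acts trivially on $\fh_{\le\chi}/\fh_{<\chi}$. A fixed Euclidean norm on $\fh$ thus gives a norm $\|\cdot\|_b$ on each $\fh_\chi$, and hence on their direct sum. In these norms the cocycle $\Ad\ell_1$ and its inverse are bounded, and on $\fh_\chi$ the cocycle has the single exponent $\chi$. When $f(\omega)$ stays in a compact set, $\|\cdot\|_b$ is comparable to a fixed norm.

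Put $x_0=V_1\in\PP(V)$. It is fixed by $P^+$, so $T_{x_0}X=\fn x_0$. The eigenvalues of $\Lambda$ on this space are the numbers $-\chi_j$, with multiplicities $d_j$.

\subsection{The laws of the flags are diffuse}

From now until the end of Section \ref{sec:measure}, we fix a Gibbs system. Let $\Omega_o$ be the set of paths that are at the vertex $o$ at time zero. Let $\bP_o^+$ and $\bP_o^-$ be the laws of the address and of the history on $\Omega_o$. By (G4), the restriction of $\bP$ to $\Omega_o$ is equivalent to $\bP_o^-\otimes\bP_o^+$, with density bounded above and below. Condition (G3) holds at every vertex once it holds at one.

\begin{lem}\label{lem:diffuse}
On $\Omega_o$, the laws of $\alpha$ and $\beta$ are diffuse on $\cF$ and $\cF^-$.
\end{lem}
\begin{proof}
Let $\tilde\mu$ be the law of $\alpha$. Let $S$ be an irreducible subvariety of least dimension with $\tilde\mu(S)>0$. Two distinct irreducible subvarieties of this dimension meet in a null set.

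By martingale convergence and recurrence, there are loops $w_n$ at $o$ such that $\bP_o^+(\alpha\in S\mid[w_n])\to1$. By (G4), $\tilde\mu(g_{w_n}^{-1}S)\to1$. So $g_{w_n}^{-1}S$ is eventually equal to one variety $S'$, and $\tilde\mu(S')=1$. For every loop $w$ at $o$, (G4) gives $\tilde\mu(g_w^{-1}S')=1$, whence $g_w^{-1}S'=S'$. By (G3), $S'=\cF$. The proof for $\beta$ is the same.
\end{proof}

\section{The Zariski closure of the fibre measures}\label{sec:fibres}

Fix $j$. The affine chart $\bA=\Hom(V_1,\bigoplus_{i>1}V_i)$ of $\PP(V)$ contains $Nx_0$. The group $P^-$ acts on it by affine maps, and $M$ acts linearly. Let $\pi_j:\bA\to\bA_j$ be the quotient by the eigenspaces of $\Lambda$ with eigenvalues less than $-\chi_j$. It is $P^-$-equivariant.

Let $R_j$ be the stabilizer of $\pi_jx_0$ in $N$. Then $N/R_j$ is embedded in $\bA_j$ as a submanifold of dimension $D_j$. The point
\[Y_j(\omega)=\pi_j(u(\omega)x_0)\in\bA_j\]
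is $\pi_{j,b}x(\omega)$ read in the frame $f^-(b)$. By \eqref{eq:p},
\begin{equation}\label{eq:Y}
Y_j(\omega)=p_nY_j(\sigma^n\omega).
\end{equation}

\begin{prop}\label{prop:R}
There is a connected subgroup $R\subset R_j$, normalized by $M$, with the following property. Almost surely, the conditional law of $u$ given $(b,Y_j)$ is a countable sum of diffuse measures on cosets $u'R$.
\end{prop}

We use Ledrappier's invariance principle in the following form (\cite{Led}; see also \cite{AV}). Let $\tau$ be an invertible ergodic transformation, and let $\mathcal A$ be a $\sigma$-algebra with $\tau^{-1}\mathcal A\subset\mathcal A$ whose iterates generate. Consider an $\mathcal A$-measurable linear cocycle over $\tau$ that is bounded, has bounded inverse, and has a single Lyapunov exponent. Then every measurable invariant field of subspaces is $\mathcal A$-measurable.

\begin{proof}
\textbf{Step 1: the closure is a cone.}
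Every finite measure on $N$ is a countable sum of mutually singular measures, each diffuse on an irreducible subvariety. To see this, remove the atoms, then the irreducible curves of positive remaining mass, and so on. Almost every point is thereby assigned a subvariety. The assignment is measurable, and it is unchanged almost everywhere when the measure is replaced by one that is absolutely continuous with respect to it.

Let $S(\omega)$ be the subvariety assigned to $u(\omega)$ by the conditional law given $(b,Y_j)$. Put $\tilde S(\omega)=u(\omega)^{-1}S(\omega)\subset R_j$. By \eqref{eq:Y}, conditioning further on $\omega_0$ and applying $\sigma$ gives the conditional law at $\sigma\omega$. With \eqref{eq:p}, this yields
\[\tilde S(\omega)=\ell_1(\omega)\tilde S(\sigma\omega)\ell_1(\omega)^{-1}.\]
So the polynomials of degree at most $m$ that vanish on $\tilde S(\omega)$ form an invariant field of subspaces. An invariant field is the sum of its intersections with the Oseledets spaces, which here are the eigenspaces of $\Lambda$. Hence $\tilde S(\omega)$ is invariant under the conjugations $c_t$ by $e^{t\Lambda}$.

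\textbf{Step 2: the closure is a coset.}
Let $u=u(\omega)$ and $S=S(\omega)$. For almost every point $u'$ of the diffuse component on $S$, Step 1 shows that $S$ is invariant under both maps $y\mapsto uc_t(u^{-1}y)$ and $y\mapsto u'c_t(u'^{-1}y)$. Compose the first at time $-t$ with the second at time $t$. The result is the left translation by $u'c_t(u'^{-1}u)u^{-1}$, which tends to $u'u^{-1}$ as $t\to+\infty$.

Thus the left stabilizer of $S$ in $N$ moves $u$ to a Zariski dense subset of $S$. This stabilizer is an algebraic subgroup, so $S$ is one of its cosets. Hence $\tilde S(\omega)$ is a connected subgroup $R(\omega)$, and its Lie algebra is the sum of its intersections with the spaces $\fh_\chi$.

\textbf{Step 3: the group is constant.}
Put $\hat\fr(\omega)=\Ad(f(\omega))\fr(\omega)$. Apply the invariance principle to $\sigma^{-1}$, the $\sigma$-algebra of histories, and the subquotients $\Ad(f)\fh_{\le\chi}/\Ad(f)\fh_{<\chi}$. It shows that the image of each graded piece of $\hat\fr$ in the corresponding subquotient depends only on $b$. Equivalently, if $f$ and $fu$ with $u\in N$ are frames of two typical paths with the same history, then $\Ad(f)^{-1}\hat\fr$ for the first path equals $\Ad(fu)^{-1}\hat\fr$ for the second. Applied to $\sigma$ and the spaces $\fh_{\ge\chi}/\fh_{>\chi}$, the principle gives the same statement for frames $f$ and $fq$, with $q\in N^+$, of paths with the same address.

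Fix a typical path $(a_0,b_0)\in\Omega_o$, with frame $f_0$ and subalgebra $\fr_0=\Ad(f_0)^{-1}\hat\fr$. Define a rational map on $H$ by
\[F(f_0qu\ell)=\Ad(\ell)^{-1}\fr_0\qquad(q\in N^+,\ u\in N,\ \ell\in M).\]
Pass from $(a_0,b_0)$ to $(a_0,b)$ and then to $(a,b)$. We find that $\Ad(f)^{-1}\hat\fr(\omega)=F(f)$ for almost every $\omega\in\Omega_o$ and every frame $f$ of $\omega$.

Let $w$ be a loop at $o$. Since $\hat\fr$ is equivariant, $F(g_w^{-1}f)=F(f)$ for the frames of almost every $\omega\in[w]$. By Lemma \ref{lem:diffuse} these frames are Zariski dense in $H$. So $F$ is invariant under left translation by $g_w^{-1}$, and by (G3) it is constant. Therefore $\fr_0$ is $M$-invariant and $\fr(\omega)=\fr_0$ on $\Omega_o$. Equivariance gives the same equality at the other vertices.
\end{proof}

Suppose that $R$ is trivial. Then the conditional law of $u$ is atomic. Since $b$ and $u$ determine $\zeta^+$, (G2) gives case (1) of Theorem \ref{thm:projection}. \emph{Until the end of Section \ref{sec:drift} we assume that $R$ is not trivial.}

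For $g\in H$ and $u\in N$ with $gu\in NP^+$, let $g*u$ be the $N$-component of $gu$. Define the \emph{displacement map}
\[\Delta(v,k)=e^v*k\qquad(v\in\fn^+,\ k\in R).\]
It is rational, with $\Delta(0,k)=k$ and $\Delta(v,0)=0$. Its denominators are products of leading block minors of $e^vk$, and these equal $1$ when $v=0$. So its Taylor coefficients in $v$ are polynomials in $k$. Let $E\subset N$ be the smallest connected subgroup that contains all values of $\Delta$. The Lie algebra $\fe\supset\fr$ is generated by the values of the Taylor coefficients.

The next lemma is where transversality is used.

\begin{lem}\label{lem:transitive}
We have $\fe+\fr_j=\fn$.
\end{lem}
\begin{proof}
The conditional laws in Proposition \ref{prop:R} have no atoms. By (G2), a typical $\omega$ has a partner $\omega'$ with $\zeta^+(\omega')\ne\zeta^+(\omega)$ and $x(\omega')=f(\omega)kx_0$ for some $k\in R$. By (A1) and \eqref{eq:ends}, $kx_0$ does not lie in $\bigoplus_{i<p}V_i$. Hence $e^{-t\Lambda}kx_0\in Rx_0$ tends to the point $x_-=V_p$ as $t\to\infty$.

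By \eqref{eq:ends} and Lemma \ref{lem:orbit}, $x_-$ lies in $Hx_0$. It is fixed by $P^-$, so $N^+x_-$ is Zariski dense in $X$. Now $Ex_0$ contains $qk'x_0$ for a Zariski dense set of pairs $(q,k')\in N^+\times R$. Its Zariski closure therefore contains $N^+\overline{Rx_0}$, and in particular $N^+x_-$. Thus $\dim Ex_0=D$, which means that $\fe x_0=\fn x_0$.
\end{proof}

\section{Drift and the proof of Theorem \ref{thm:projection}}\label{sec:drift}

Fix a vertex $o$. In this section we work on $\Omega_o$ with the product measure $\bP_o^-\otimes\bP_o^+$. This changes probabilities by bounded factors only. Let $\tilde\mu$ be the law of $\alpha$.

The \emph{leaves} of a history $b$ are the sets $fuRP^+\subset\cF$ with $u\in N$, where $f$ is any lift of $\beta(b)$. They do not depend on the lift, because $M$ normalizes $R$. The \emph{sheets} of $b$ are the sets $f^-(b)uEP^+$.

Take the conditional measures of $\tilde\mu$ on the sheet and on the leaf through $\alpha(\omega)$, and transport them by $f(\omega)^{-1}$. We obtain probability measures $\mu_\omega$ on $E$ and $\eta_\omega$ on $R$. By Proposition \ref{prop:R}, $\eta_\omega$ is almost surely diffuse. Its support almost surely contains $0$.

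Consider a second history whose flag is $f(\omega)qP^-$, with $q\in N^+$. If $u\in N$ and $u^{-1}qP^-=q_uP^-$ with $q_u\in N^+$, then $f(\omega)uq_u$ is a lift of this flag. So, in the chart $f(\omega)N$, the leaf of the second history through $u$ is
\begin{equation}\label{eq:leaf}
\{u\cdot(q_u*k):k\in R\}\subset uE.
\end{equation}
In particular, up to null sets, the leaves of the second history refine the sheets of the first.

\subsection{Tubes fitted to the displacements}

For $T\ge1$, the element $\ell^T=\ell_T(\sigma^{-T}\omega)$ depends only on $b$. Define
\[\cB_T=\{v\in\fn^+:\|\Ad(\ell^T)v\|_{b(\sigma^{-T}\omega)}\le1\}.\]
By Section \ref{sec:frames}, $C^{-1}\cB_T\subset\cB_{T+1}\subset C\cB_T$. There are also constants $c_0,C_0>0$ such that, almost surely for all large $T$, the set $\cB_T$ contains the ball of radius $e^{-C_0T}$ and lies in the ball of radius $e^{-c_0T}$. Let $\mathcal H$ be the set of histories for which this holds for all $T\ge T_0$. Its probability tends to $1$ as $T_0\to\infty$. Below we take $b\in\mathcal H$ and $T\ge T_0$.

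Write $\fe=\fc\oplus\fr$ for a fixed complement $\fc$, and let $B_\fc$ and $B_\fr$ be the unit balls. Let $\Delta^\tau$ be the Taylor polynomial of $\Delta$ of order $\tau$ in $v$; the integer $\tau$ is fixed in the next proof. Let $\mathcal C_T\subset\fe$ be the symmetric convex hull of the elements
\[\Delta^\tau(v,k),\qquad v\in\cB_T,\ k\in B_\fr,\]
and of all their iterated brackets. Let $\cS_T\subset\fc$ be the John ellipsoid of the projection of $\mathcal C_T$ to $\fc$. Let $A_T$ be a linear map of $\fe$ that is the identity on $\fr$ and maps $B_\fc$ onto $\cS_T$. The \emph{tubes} are
\[\cT_K=K(\cS_T+B_\fr)\subset E\qquad(K\ge1).\]
They depend on $b$ and $T$ but not on the address. Finally, put
\[[y,z]_T=A_T^{-1}[A_Ty,A_Tz],\qquad\Delta_T(v,k)=A_T^{-1}\Delta\big(\Ad(\ell^T)^{-1}v,k\big).\]

\begin{lem}\label{lem:shape}
If $\tau$ is large enough, the following hold.
\begin{enumerate}
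\item[(1)] $\cS_T\subset Ce^{-c_0T}B_\fc$ and $C^{-1}\cS_T\subset\cS_{T+1}\subset C\cS_T$.
\item[(2)] The brackets $[\cdot,\cdot]_T$ are uniformly bounded.
\item[(3)] Suppose that $T\to\infty$ and $f(\sigma^{-T}\omega)$ stays in a compact subset of $H$. Along a subsequence, $[\cdot,\cdot]_T$ converges to a nilpotent Lie bracket on $\fe$, for which $\fc$ is an ideal and $\fr$ keeps its original bracket. Moreover, $\Delta_T$ converges in $C^1_{\rm loc}$ to a polynomial map $\Delta_\infty$. The values of $\Delta_\infty$ generate the limit Lie algebra, and the $\fr$-component of $\Delta_\infty(v,k)$ is $k$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\Delta^\tau(v,k)=k+O(e^{-c_0T})$ on $\cB_T\times B_\fr$, and $\fe$ is nilpotent. So $\mathcal C_T$ is bounded, contains $B_\fr$, and lies within $Ce^{-c_0T}$ of $\fr$. It is therefore comparable to $\cS_T+B_\fr$. Since $[\mathcal C_T,\mathcal C_T]\subset\mathcal C_T$, we get (2).

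By interpolation, each homogeneous part of $\Delta^\tau(v,k)$ in $v$ is a bounded linear combination of the values $\Delta^\tau(iv/\tau,k)$, $0\le i\le\tau$. Thus dilating $\cB_T$ by a bounded factor dilates $\mathcal C_T$ by at most a bounded factor. This gives (1).

Finitely many values of Taylor coefficients generate $\fe$. The same interpolation shows that, for large $\tau$, the set $\mathcal C_T$ contains a ball of $\fe$ of radius $c(\tau)e^{-C_1T}$, where $C_1$ does not depend on $\tau$. Choose $\tau$ with $c_0\tau>C_1$. The remainder $\Delta-\Delta^\tau$ takes values in $\fe$, so its contribution to $\Delta_T$ tends to zero in $C^1_{\rm loc}$.

Under the hypothesis of (3), $\Ad(\ell^T)\cB_T$ is comparable to a fixed ball. The contribution of $\Delta^\tau$ to $\Delta_T$ is then a bounded sequence of polynomials of bounded degree, and it converges along a subsequence. The sets $A_T^{-1}\mathcal C_T$ contain a fixed ball. In the limit, the values of $\Delta_\infty$ and their brackets therefore span $\fe$. Finally, $A_T$ is a homomorphism from $[\cdot,\cdot]_T$ to $[\cdot,\cdot]$, and it converges to the projection onto $\fr$ along $\fc$. This gives the remaining assertions.
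\end{proof}

By (2), there is $\delta>0$ such that the symmetric set $\mathcal U=\delta\cT_1$ satisfies $\mathcal U\cdot\mathcal U\subset\cT_1$. Also, $\cT_K$ is covered by $C_K$ left translates of $\mathcal U$, uniformly in $b$ and $T$. Hence, for every finite measure $\vartheta$ on $E$ and every function $g\ge0$,
\begin{equation}\label{eq:average}
\int\frac1{\vartheta(u\cT_1)}\int_{u\cT_K}g\,d\vartheta\;d\vartheta(u)\le C_K\int g\,d\vartheta.
\end{equation}
Indeed, by Fubini it is enough to show that $\int_{u'\cT_K}\vartheta(u\cT_1)^{-1}d\vartheta(u)\le C_K$, and each translate of $\mathcal U$ contributes at most $1$ to this integral. We apply \eqref{eq:average} on each sheet. With $g=1$, it shows that $\mu_\omega(\cT_K)/\mu_\omega(\cT_1)$ has expectation at most $C_K$.

\subsection{The transverse measures become uniform}

Fix a continuous function $\phi_0$ on $\fr$ with $1_{B_\fr}\le\phi_0\le1_{2B_\fr}$. Define
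\[m_T(\omega)=\frac1{\vol(\cS_T)}\int1_{\cS_T}(t)\,\phi_0(k)\,d\mu_\omega(t+k)\qquad(t\in\fc,\ k\in\fr).\]

\begin{prop}\label{prop:flat}
On $\{b\in\mathcal H\}$, the ratio $m_{T+1}/m_T$ tends to $1$ in probability.
\end{prop}
\begin{proof}
\textbf{Step 1: resampling the history.}
For each vertex $o'$, let $b'_{o'}$ have law $\bP^-_{o'}$, independently of everything else. Let $b_T$ be obtained from $b$ by keeping its last $T$ edges and replacing the rest by $b'_{o'}$, where $o'$ is the vertex at time $-T$. By (G4), the law of $(a,b_T)$ is at most $C$ times the law of $(a,b)$. Approximation by functions of finitely many edges shows that $F(a,b_T)-F(a,b)\to0$ in $L^1$ for every bounded measurable $F$.

Choose a countable family $\mathcal D\subset C_c(\cF)$ such that every $\phi\in C_c(\cF)$ is a uniform limit of members supported in any given neighbourhood of $\supp\phi$. For $\phi\in\mathcal D$, let $\bar\phi(\alpha',b)$ be the mean of $\phi$ for the conditional measure of $\tilde\mu$ on the leaf of $b$ through $\alpha'$. Writing $\alpha'=f(\omega)uP^+$, put
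\[e_T(\phi,K)=\frac1{\mu_\omega(\cT_1)}\int_{\cT_K}\Big(|\bar\phi(\alpha',b)-\bar\phi(\alpha,b)|+|\bar\phi(\alpha',b_T)-\bar\phi(\alpha',b)|\Big)\,d\mu_\omega(u).\]
We claim that $e_T(\phi,K)\to0$ in probability. For the second term this follows from \eqref{eq:average} and the previous paragraph. For the first term, fix $b$ and view $\bar\phi(\cdot,b)$ as a function on $N/R$. Approximate it in $L^1$ by a continuous function, and control the error by \eqref{eq:average}. For a continuous function the claim is clear, because the image of a tube in $N/R$ shrinks to a point.

\textbf{Step 2: a limit measure.}
Suppose that $|m_{T+1}/m_T-1|>\epsilon$ with probability at least $\epsilon$ along a sequence of times. Pass to a subsequence along which $e_T(\phi,K)\to0$ almost surely, for all $\phi\in\mathcal D$ and all integers $K$.

The frames $f(\sigma^{-T}\omega)$ are tight, and so is $\mu_\omega(\cT_K)/\mu_\omega(\cT_1)$ for each $K$. By Fatou's lemma we can fix a typical $\omega$ and a further subsequence with these properties:
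\begin{itemize}
\item $|m_{T+1}/m_T-1|>\epsilon$;
\item $e_T(\phi,K)\to0$ for all $\phi$ and $K$ and almost every choice of the $b'_{o'}$;
\item the vertex $o'$ at time $-T$ is constant, and $f(\sigma^{-T}\omega)$ converges to some $f_\infty\in H$;
\item the conclusions of Lemma \ref{lem:shape}(3) hold, and the ellipsoids $A_T^{-1}\cS_{T+1}$ converge;
\item the measures $\nu_T=(A_T^{-1})_*\mu_\omega/\mu_\omega(\cT_1)$ converge vaguely to a Radon measure $\nu\ne0$.
\end{itemize}
Give $\fe$ the limit group law. It is a semidirect product $\fc\rtimes R$. Write
\[\Delta_\infty(v,k)=z(v,k)\cdot k,\qquad z(v,k)\in\fc.\]
The map $z$ is polynomial, and $z(0,k)=z(v,0)=0$. Put $\eta=\eta_\omega$.

\textbf{Step 3: the tilted leaves.}
Let $v_T\to v$ in $\fn^+$, and put $q=(\ell^T)^{-1}e^{v_T}\ell^T$. Then $q$ tends to the identity. For $u\in N$, define $v_{T,u}\in\fn^+$ by
\[\big(\ell^Tu(\ell^T)^{-1}\big)^{-1}e^{v_T}P^-=e^{v_{T,u}}P^-.\]
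Since $\Ad\ell^T$ tends to zero on $\fn$, the maps $u\mapsto v_{T,u}$ converge in $C^1_{\rm loc}$ to the constant $v$. In the notation of \eqref{eq:leaf}, $q_u=(\ell^T)^{-1}e^{v_{T,u}}\ell^T$. For $t\in\fc$ and $k\in R$, put
\[\Theta_T(t,k)=A_T^{-1}\big((A_Tt)\cdot(q_{A_Tt}*k)\big).\]
For fixed $t$, this parametrizes the rescaled leaf of the flag $f(\omega)qP^-$ through $A_Tt$. By Lemma \ref{lem:shape}, $\Theta_T$ converges in $C^1_{\rm loc}$ to the diffeomorphism
\[\Theta_v(t,k)=t\cdot z(v,k)\cdot k.\]
In particular, $\Theta_T$ is injective on any given compact set for large $T$, and the inverses converge locally uniformly.

We record one more identity. Let $k_1,k\in R$ and $u=q*k_1$. Then $qk_1=uq_u\ell'$, where $\ell'\in M$ tends to the identity. Hence
\[q*(k_1k)=u\cdot\big(q_u*(\ell'k\ell'^{-1})\big),\]
and $\ell'k\ell'^{-1}\in R$ tends to $k$. In the limit, $\Delta_\infty(v,\cdot)$ is a homomorphism. Equivalently,
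\begin{equation}\label{eq:cocycle}
z(v,k_1k)=z(v,k_1)\cdot k_1z(v,k)k_1^{-1}\qquad\text{for all }v\in\fn^+.
\end{equation}

\textbf{Step 4: product structure.}
The flag of $b_T$ has the form considered in Step 3, where $v_T$ is given by $f(\sigma^{-T}\omega)^{-1}\beta(b'_{o'})=e^{v_T}P^-$. By Lemma \ref{lem:diffuse}, for almost every $b'_{o'}$ the vectors $v_T$ converge to the vector $v$ given by $f_\infty^{-1}\beta(b'_{o'})=e^vP^-$. The law of $v$ is diffuse on $\fn^+$. We claim that
\begin{equation}\label{eq:product}
(\Theta_v^{-1})_*\nu=\theta_v\otimes\eta
\end{equation}
for some Radon measure $\theta_v$ on $\fc$.

Let $\psi\in C_c(\fc)$. Define a function $\Psi_T$ of the leaves of $b_T$: it equals $\psi(t)$ on the leaf through $A_Tt$ for $t\in\supp\psi$, and it vanishes on the other leaves. This is well defined for large $T$. Indeed, if two such points lie on one leaf, then the parameter $k$ joining them is small, and $\Theta_T$ is injective on compact sets.

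Let $\phi_1,\phi_2\in\mathcal D$ be supported in the chart $f(\omega)NP^+$. The leaves of $b_T$ refine the sheets of $b$, so
\[\int\phi_1\,\bar\phi_2(\cdot,b_T)\,\Psi_T\,d\mu_\omega=\int\phi_2\,\bar\phi_1(\cdot,b_T)\,\Psi_T\,d\mu_\omega.\]
Both integrands vanish outside the points $A_T\Theta_T(t,k)$ with $(t,k)$ in a fixed compact set. These points lie in $\cT_K$ for a fixed $K$. Divide by $\mu_\omega(\cT_1)$. Since $e_T\to0$, we may replace $\bar\phi_i(\cdot,b_T)$ by the constant $\bar\phi_i(\alpha,b)=\int\phi_i\,d\eta$, where $\phi_i$ is read in the chart. Since $A_T\Theta_T(t,k)\to k$, we obtain
\[\int\phi_2\,d\eta\int\psi(t)\phi_1(k)\,d(\Theta_v^{-1})_*\nu=\int\phi_1\,d\eta\int\psi(t)\phi_2(k)\,d(\Theta_v^{-1})_*\nu.\]
This proves \eqref{eq:product}. The same argument with $b$ in place of $b_T$ proves it for $v=0$.

\textbf{Step 5: invariance.}
Compare \eqref{eq:product} for $v$ and for $0$. For $\eta$-almost every $k$, the measure $\theta_0$ is the right translate of $\theta_v$ by $z(v,k)$. So the closed group $Z\subset\fc$ of right translations preserving $\theta_0$ contains
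\[z(v,k)^{-1}z(v,k')\]
for almost every triple $(v,k,k')$. When $k$ and $k'$ are near $0$ and $v$ is bounded, this element is near the identity. It then lies in the identity component $Z^\circ$, which is a linear subspace. Such triples form a set of positive measure for a diffuse measure, and the expression is polynomial. Hence it lies in $Z^\circ$ for all $(v,k,k')$. Taking $k=0$, we see that $Z^\circ$ contains every value of $z$.

Let $Z_1\subset Z^\circ$ be the smallest connected subgroup that contains the values of $z$. By \eqref{eq:cocycle}, $R$ normalizes $Z_1$. The group $Z_1R$ contains all values of $\Delta_\infty$, so it is the whole limit group by Lemma \ref{lem:shape}(3). Hence $Z_1=\fc$, and $\theta_0$ is a Haar measure.

Translations in a nilpotent group are unipotent in exponential coordinates. Therefore, in the linear coordinates $\fe=\fc\oplus\fr$, the measure $\nu$ is a positive multiple of $\mathrm{Leb}\otimes\eta$. Up to a common factor, $m_T$ and $m_{T+1}$ are the integrals of $\phi_0(k)$ against $\nu_T$ over the ellipsoids $B_\fc$ and $A_T^{-1}\cS_{T+1}$, each divided by its volume. Since $\int\phi_0\,d\eta>0$, their ratio tends to $1$. This contradicts Step 2.
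\end{proof}

\subsection{Proof of Theorem \ref{thm:projection}}

By Lemma \ref{lem:shape}(1) and \eqref{eq:average}, the ratios $m_{T+1}/m_T$ have bounded expectation. Their positive logarithms are thus uniformly integrable, and by Proposition \ref{prop:flat} they tend to zero in $L^1$. Summing over $T$, we find that $T^{-1}\log^+m_T\to0$ in probability on $\{b\in\mathcal H\}$.

Fix $\epsilon>0$. Let $G$ be the set where $b\in\mathcal H$, the elements $f^-(b)$ and $u(\omega)$ lie in fixed compact sets, and
\[\mu_\omega(\cT_1)\le e^{\epsilon T}\vol(\cS_T).\]
Its probability is as close to $1$ as we wish if $T_0$ and the compact sets are large and then $T$ is large.

Let $B\subset\bA_j$ be a ball of radius $r=e^{-c_0T}$. Fix $b$ and a sheet, viewed as a coset of $E$ in $N$. Among the points of this sheet that come from $G\cap\{Y_j\in B\}$, choose a maximal family $(u_i)$ with the sets $u_i\mathcal U$ disjoint. The tubes $u_i\cT_1$ cover all these points.

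By Lemma \ref{lem:shape}(1), the sets $u_i\mathcal U$ lie in a fixed compact set and project into a ball of radius $Cr$ in $\bA_j$. By Lemma \ref{lem:transitive}, the projection from the sheet to $N/R_j$ is a submersion. So the sets $u_i\mathcal U$ have total volume at most $Cr^{D_j}$, and there are at most $Cr^{D_j}/\vol(\cS_T)$ of them. The conditional measure of $G\cap\{Y_j\in B\}$ on the sheet is therefore at most $Ce^{\epsilon T}r^{D_j}$.

Integrate over the sheets and take the union over the vertices. As $\epsilon$ is arbitrary, this proves case (2), both for $Y_j$ and for $\pi_{j,b}x$. \qed

\section{Proof of Theorem \ref{thm:measure}}\label{sec:measure}

The passage from projections to dimension is a counting version of the argument of Ledrappier and Young \cite{LY}. Let $Y_j^r$ denote the dyadic cube of $\bA_j$, of side comparable to $r$, that contains $Y_j$.

\begin{lem}\label{lem:posterior}
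Let $\epsilon>0$ and $1\le j\le J$. For all large $n$ there is $r_j>0$ such that, with probability at least $1-\epsilon$,
\begin{equation}\label{eq:posterior}
\bP\big(\omega_{[0,n)}\mid b,Y_j^{r_j}\big)\ge\exp\big(-n(h-\min(h,S_j)+\epsilon)\big).
\end{equation}
\end{lem}
\begin{proof}
In case (1) of Theorem \ref{thm:projection}, $\bP(\omega_{[0,n)}\mid b,Y_j)$ is at least the mass of the atom at the address. This mass is positive and does not depend on $n$. The lemma follows by martingale convergence as $r_j\to0$.

In case (2), take $r=e^{-(\chi_J+2)n}$ and a small $\epsilon'>0$. We show that each of the following holds with probability close to $1$ for large $n$:
\[\bP(\omega_{[0,n)}\mid b)\ge e^{-n(h+\epsilon')},\qquad
\bP(Y_j^r\mid b)\le r^{D_j-\epsilon'},\qquad
\bP(Y_j^r\mid b,\omega_{[0,n)})\ge e^{n(S_j-2\epsilon')}r^{D_j}.\]
The first is the Shannon--McMillan--Breiman theorem together with (G4). The second follows from case (2), because the cubes in which $G$ has less than half of the mass have total mass at most $2\bP(G^c)$.

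For the third, use \eqref{eq:p} and \eqref{eq:Y}. With probability close to $1$, the elements $f$ and $u$ at times $0$ and $n$ lie in fixed compact sets, and $\ell_n$ obeys the Oseledets estimates. Then $Y_j(\omega)\in p_nK$ for a fixed compact set $K\subset N/R_j$. The map $p_n$ is determined by $b$ and $\omega_{[0,n)}$. It has Jacobian at most $e^{-n(S_j-\epsilon')}$ for the invariant volume of $N/R_j$, and its inverse is $e^{(\chi_J+1)n}$-Lipschitz. Hence $p_nK$ meets at most $Ce^{-n(S_j-\epsilon')}r^{-D_j}$ cubes. Those of conditional mass less than $e^{n(S_j-2\epsilon')}r^{D_j}$ carry total mass at most $Ce^{-n\epsilon'}$.

Bayes' formula now gives \eqref{eq:posterior}, if $\epsilon'$ is small compared with $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Fix a small $\epsilon>0$. Choose $n$ so large that Lemma \ref{lem:posterior} applies to every $j$ and that $2\cdot3^d\le e^{\epsilon n}$. Call $\omega$ \emph{good} if \eqref{eq:posterior} holds for every $j$ and $f(\omega),u(\omega)$ lie in fixed large compact sets. The probability of not being good is $O(\epsilon)$.

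Apply the ergodic theorem for $\sigma^n$ with Markov's inequality, and then the theorems of Oseledets and Shannon--McMillan--Breiman. We obtain a constant $C$ and a set $G$ of probability $1-O(\sqrt\epsilon)$ on which:
\begin{itemize}
\item[(i)] $f(\omega)$ and $u(\omega)$ lie in fixed compact sets;
\item[(ii)] for $m\ge C$, at most $\sqrt\epsilon\,m$ of the paths $\sigma^{in}\omega$, $0\le i<m$, are not good;
\item[(iii)] $\bP(\omega_{[0,t)}\mid b)\le Ce^{-t(h-\epsilon)}$ for all $t$;
\item[(iv)] whenever $\sigma^t\omega$ is good, $p_t^{-1}$ is $Ce^{(\chi_j+\epsilon)t}$-Lipschitz on $\bA_j$ for each $j$.
\end{itemize}

Fix $b$ and a ball $B\subset\PP(V)$ of small radius $r$. Let $F$ be the set of $\omega\in G$ with history $b$ and $x(\omega)\in B$. Put
\[m_j=\Big\lfloor\frac{(1-\epsilon)\log(1/r)}{n(\chi_j+\epsilon)}\Big\rfloor,\qquad m_{J+1}=0.\]
We count the words of length $m_1n$ that begin elements of $F$.

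Let $m_{j+1}\le i<m_j$ and let $w$ be a word of length $in$. Consider the paths $\omega\in F\cap[w]$ for which $\sigma^{in}\omega$ is good. Their shifts all have the same history. By \eqref{eq:Y} and (iv), the points $Y_j(\sigma^{in}\omega)$ lie within $Cr^\epsilon$ of each other. For small $r$ they lie in at most $3^d$ cubes of side $r_j$. By \eqref{eq:posterior}, these paths continue $w$ by at most
\[3^d\exp\big(n(h-\min(h,S_j)+\epsilon)\big)\]
different words of length $n$.

There are at most $2^{m_1}$ choices for the set of steps that are not good. By (ii), these steps contribute a factor $e^{O(\sqrt\epsilon)m_1n}$. Multiply the resulting count by the bound in (iii). We obtain
\[\bP(F\mid b)\le C\exp\Big(-n\sum_j(m_j-m_{j+1})\min(h,S_j)+O(\sqrt\epsilon)m_1n\Big)\le r^{\dLY\bP-O(\sqrt\epsilon)}\]
for small $r$, by \eqref{eq:LY}.

Let $\mu(A)>0$. For small $\epsilon$ there is a history $b$ with $\bP(G\cap\{x\in A\}\mid b)>0$. The mass distribution principle gives $\dH A\ge\dLY\bP-O(\sqrt\epsilon)$. Let $\epsilon\to0$.
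\end{proof}

\section{Proofs of the results on limit sets}\label{sec:proofs}

\subsection{Approximation of the exponent and proof of Theorem \ref{thm:main}}

For Zariski dense groups, a variational principle of the following kind is proved in \cite{JLPX}. Our construction follows Katok's horseshoe argument \cite{Kat}, and it does not need $H$ to be reductive.

\begin{prop}\label{prop:approx}
For every $s<s_X(\rho)$ there is a Gibbs system with one vertex and a Bernoulli measure $\bP$ such that $\dLY\bP\ge s$.
\end{prop}
\begin{proof}
\textbf{Step 1: returning words.}
By \eqref{eq:VP}, there is an ergodic measure on $\Sigma$ with $h>\psi^s$. Apply Section \ref{sec:frames} to its natural extension. After conjugating $\rho$ by an element of $H$, we may assume that the identity lies in the support of the law of $f(\omega)$.

Choose elements $c_1,\dots,c_m\in\rho(\Gamma)\cap NP^+$ that generate $\rho(\Gamma)$ and such that $x_0,c_1x_0,\dots,c_mx_0$ are distinct. To do so, take generators $\gamma$ that do not fix $x_0$, and for each in turn adjoin $c$ and $c\gamma$ with $c\in\rho(\Gamma)$ Zariski generic. Put $c_0=\mathrm{id}$.

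Take a small closed ball $O\subset N$ about $0$ such that the sets $c_iOx_0$ are disjoint, and a closed ball $K\subset N$ with $c_iOP^+\subset KP^+$ for all $i$. Take a compact neighbourhood $\mathcal W$ of the identity in $H$ such that $\mathcal W^{-1}K\subset NP^+$ and $\mathcal W\cdot\frac12O\subset OP^+$.

Fix $\epsilon>0$. Choose a set of positive measure on which $f(\omega)\in\mathcal W$ and on which the Oseledets and Shannon--McMillan--Breiman limits are uniform. Consider the paths that lie in this set at times $0$ and $n$. For arbitrarily large $n$, they give at least $e^{n(h-\epsilon)}$ distinct elements $g\in\Gamma$ of length $n$. Each has the form
\[g=f\ell f'^{-1},\qquad f,f'\in\mathcal W,\quad\ell\in M,\]
where the singular values of $\Ad\ell$ on $\fh_\chi$ lie between $e^{n(\chi-\epsilon)}$ and $e^{n(\chi+\epsilon)}$. For large $n$ and $u\in K$, it follows that
\begin{equation}\label{eq:pingpong}
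gu=u'\,p\,\ell\,p',
\end{equation}
with $u'\in O$ and with $p,p'$ in a compact subset of $P^+$ independent of $n$. The map $u\mapsto u'$ is $Ce^{-cn}$-Lipschitz.

\textbf{Step 2: separation.}
The element $g^{-1}$ lies on a geodesic ray to a point $\zeta^-$ with $\xi^*(\zeta^-)=f'\bigoplus_{i>1}V_i$. This hyperplane is uniformly far from $Kx_0$. By (A1), every $\zeta$ with $\xi(\zeta)\in Kx_0$ is uniformly far from $\zeta^-$. So a geodesic ray to $g\zeta$ passes within a distance of $g$ that is bounded independently of $n$.

Keep a subset $\mathcal G_0$ of the elements $g$ that is sufficiently separated in the word metric. This loses only a constant factor in cardinality. The sets $g(Kx_0\cap L(\rho))$, $g\in\mathcal G_0$, are then disjoint. Fix $g_*\in\mathcal G_0$ and put
\[\mathcal G=\mathcal G_0\cup\{g_*c_ig_*:1\le i\le m\}.\]
The elements of $\mathcal G$ map $OP^+$ into itself by contractions, and they map $Ox_0\cap L(\rho)$ to disjoint sets.

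\textbf{Step 3: the Gibbs system.}
Let $\bP$ be the uniform Bernoulli measure on $\mathcal G^{\mathbb Z}$. A product of $t$ letters contracts $X$ near $x_0$ by a factor $e^{-t}$, so its word length is at least $ct$. This is (G1).

The contractions assign to each address a point $u(a)\in O$, and $x(\omega)=u(a)x_0$. Indeed, the normalized products $g_{\omega[0,t)}$ accumulate on rank one maps with image $x(\omega)$, whose kernels do not contain the Zariski dense set $Ox_0$. By Step 2 the coding is injective, which gives (G2). The Zariski closure of the semigroup is a group containing $g_*$ and all the $c_i$, which gives (G3). Condition (G4) is clear.

The entropy of $\bP$ is at least $n(h-2\epsilon)$. Trivialize $TX$ by the elements $u(a)$. By \eqref{eq:pingpong}, the derivative of a letter of $\mathcal G_0$ is the action of $p\ell p'$ on $T_{x_0}X$. The derivative of each of the $m$ other letters is a product of two such terms and a bounded element of $P^+$, and these letters have frequency $m/|\mathcal G|\to0$.

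The group $P^+$ preserves the filtration of $T_{x_0}X$ by the sums of the eigenspaces with eigenvalues at least $-\chi_j$. The Lyapunov exponents are those of the graded pieces. So, for each $j$, the measure $\bP$ has $d_j$ contraction rates within $2\epsilon n$ of $n\chi_j$. Since $h>\psi^s$, we get $\dLY\bP\ge s$ when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The measures given by Proposition \ref{prop:approx} are carried by $L(\rho)$. By Theorem \ref{thm:measure}, $\dH L(\rho)\ge s_X(\rho)$. Proposition \ref{prop:upper} gives the opposite bound for the upper box dimension.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:borel} and Corollary \ref{cor:jump}}

\begin{proof}[Proof of Theorem \ref{thm:borel}]
The function $\zeta\mapsto\dim(\widehat T_\zeta\cap\xi^i(\zeta))$ is invariant and upper semicontinuous. By minimality it is constant, so $I$ is well defined.

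For any ergodic measure on $\Sigma$, the Oseledets spaces are lines, and $\xi^i(\zeta^+)$ is the sum of the first $i$ of them. The invariant field $\widehat T$ is a sum of these lines, namely those with index in $\{1\}\cup I$. Hence $\psi^s=\psi_s^I(\lambda)$, where $\lambda$ is the Lyapunov vector. The function $\kappa$ is additive along geodesics up to a bounded error \cite{BPS}. By \eqref{eq:VP}, $P(s)$ is therefore the exponential growth rate of
\[\sum_{|\gamma|=n}\exp\big(-\psi^I_s(\kappa(\rho(\gamma)))\big).\]
This proves the first assertion. The ambient pressure $P_{\rm A}(s)$, which defines $\sA$, is obtained in the same way from the index set $\{2,\dots,d\}$.

If $I$ contains $2,\dots,\lceil\sA\rceil+1$, then $P=P_{\rm A}$ on $[0,\lceil\sA\rceil]$, and so $s_X=\sA$. Suppose that it does not. If $D<\lceil\sA\rceil$, then $s_X\le D<\sA$. Otherwise $\lceil\sA\rceil\le D<d-1$, so $P_{\rm A}(\sA)=0$. The Borel Anosov gaps give $P(\sA)<P_{\rm A}(\sA)$, and again $s_X<\sA$.
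\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jump}]
By \cite{LPX}, $\sA$ is continuous, $\sA(\rho_1)=3/2$, and the corollary holds for irreducible $\rho$. Suppose that $\rho$ preserves a line $V_0\subset\R^3$ but no plane. By Theorem \ref{thm:main}, it is enough to show that $X=\PP(\R^3)$.

For $\rho$ near $\rho_1$, the action on $V/V_0$ is close to $\rho_0$, and so it is strongly irreducible. Let $U\subset\Hom(V/V_0,V_0)$ be the group of elements of the Zariski closure of $\rho(\Gamma)$ that act trivially on $V_0$ and on $V/V_0$. It is an invariant linear subspace, so it is zero or everything.

If $U=0$, then the Zariski closure is reductive and $V_0$ has an invariant complement. This is excluded. So $U$ is everything, and $X$ contains the projective line joining $V_0$ to any other point of $L(\rho)$. By strong irreducibility on $V/V_0$ there are infinitely many such lines. Hence $X=\PP(\R^3)$.
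\end{proof}

\subsection{Proof of Theorem \ref{thm:PS}}

Let $\delta$ be the critical exponent of $\psi^I_s$, and put $\phi=\delta\psi^I_s$. Since $P(s)\ge0$, we have $\delta\ge1$. We use the following facts about the Patterson--Sullivan measure $m$ of $\phi$, viewed on $\partial\Gamma$ \cite{Sam,CZZ}.
\begin{itemize}
\item It is unique, so it does not change when we pass to a subgroup of finite index.
\item For a large fixed radius, the shadow of $\gamma$ has measure comparable to $e^{-\phi(\kappa(\rho(\gamma)))}$.
\item The associated Bowen--Margulis--Sullivan measure is ergodic and has full support. In particular, for $m$-almost every $\zeta$, a ray to $\zeta$ follows some translate of any given geodesic segment within a uniformly bounded distance.
\end{itemize}

Take the finite automaton of shortlex words \cite{ECH}. On its paths, $\phi$ applied to the Iwasawa cocycle at the limit flags defines a H\"older function $F$. The Birkhoff sum of $F$ along a word $w$ is $\phi(\kappa(g_w))+O(1)$. Since $\phi$ has critical exponent one, some strongly connected component has pressure zero for $-F$. Let $\bP$ be the equilibrium state on this component \cite{Bow}. Then
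\[\bP[w]\asymp e^{-\phi(\kappa(g_w))},\qquad h=\phi(\lambda).\]
This gives (G4). Paths are geodesics, and distinct paths from one vertex have distinct products. This gives (G1) and (G2).

Boundedly many paths of length $|\gamma|$ have continuations that end in the shadow of $\gamma$. Shadows are comparable to balls of a visual metric, and $m$ is doubling. By the Vitali covering lemma, the law of $\zeta^+$ is absolutely continuous with respect to $m$.

By the third fact, every geodesic segment is then followed by a path of the component. So $\Gamma$ is covered by finitely many sets $\gamma\Gamma_o\gamma'$, where $\Gamma_o$ is the group generated by the loops at a vertex. Since $H$ is irreducible as a variety, this gives (G3).

We thus have a Gibbs system with $h=\delta\psi^I_s(\lambda)\ge\psi^s$, that is, $\dLY\bP\ge s$. A set of full measure for $\xi_*m$ has full $\mu$-measure, so its dimension is at least $s$ by Theorem \ref{thm:measure}. The reverse inequality holds because $\xi_*m$ is carried by $L(\rho)$. \qed

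\end{document}
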